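\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\dom}{\mathscr{D}}
\newcommand{\am}{\mathfrak{m}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcounter{remark}[section]
\newenvironment{rem}[1]{\stepcounter{remark}\medskip\noindent\textit{Remark \thesection.\theremark\ (#1)}\\}{\medskip}

\begin{document}

\title{Area Minimality of the $(1,2)$ Schoen-Wolfson Cone and the Double-Covering Problem of Incompressible Elasticity}
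\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Plateau problem for Lagrangian discs in $\C^2$. Schoen and Wolfson showed that its solutions can have conical singularities. They listed the possible cones and proved indirectly that at least one of them minimizes area. We prove that the simplest one, the $(1,2)$ cone, is the unique area minimizer among Lagrangian discs with the same boundary. As a consequence we settle the double-covering conjecture of planar elasticity: the map $re^{i\vartheta}\mapsto re^{2i\vartheta}/\sqrt2$ is the unique minimizer of the Dirichlet energy among area-preserving maps of the disc with its boundary values. The proof adapts the potential function method developed for giant vortices in rotating condensates. For the other stable cones we obtain minimality of the Dirichlet energy, and minimality of the area under a discrete symmetry assumption.
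\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

A surface in $\C^2$ is Lagrangian if the standard symplectic form vanishes on it. Minimizing area under this constraint was proposed as a way to construct minimal Lagrangian surfaces, and the existence and regularity theory is due to Schoen and Wolfson \cite{SW}. In contrast with classical least area discs, the minimizers can have isolated singularities that are not branch points. These are modelled on explicit cones $\cone_{p,q}$, labelled by coprime positive integers, which we order so that $p<q$. The following picture emerges from \cite[Section 7]{SW}:
\begin{itemize}
\item If $q-p\geq2$, the cone is unstable under Hamiltonian deformations;
\item If $q-p=1$, it is stable under such deformations supported away from the vertex;
\item At least one of the cones $\cone_{p,p+1}$ minimizes area among Lagrangian discs.
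\end{itemize}
The last fact comes from a topological obstruction, the Maslov index, and the argument does not tell which cone is minimizing. The conjecture of Schoen and Wolfson, as recorded in \cite{LW}, singles out $\cone_{1,2}$ as the only one. Later work has produced homology classes without regular minimizers \cite{W2}, Brakke flows resolving the other cones \cite{LW} and stationary surfaces with several conical points \cite{GOR}. To our knowledge, however, no particular cone has been shown to be minimizing.

A second open problem comes from incompressible elasticity. Ball \cite{Ba} considered deformations of a disc that wrap its boundary twice around a circle. No area-preserving map with these boundary values is continuously differentiable. The natural candidate for the state of least energy is the double-covering map, a Lipschitz equilibrium with a point singularity (see \cite{BOP,Be}). The conjecture that it is the global minimizer was studied by Bevan \cite{Be}, who proved minimality under conditions on the Fourier modes of the competitor. Bevan and Deane \cite{BD} proved it for competitors obtained by composing the map with an area-preserving map on one side only, and obtained local results for compositions on both sides.

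The graph of an area-preserving map becomes Lagrangian after a reflection (see, e.g., \cite{W1}), and the double-covering map corresponds in this way to $\cone_{1,2}$. We shall therefore treat the two problems together.

\medskip

Let $\ba\subset\C$ be the unit disc, with points $x=re^{i\vartheta}$. For $u=(u_1,u_2)\in H^1(\ba;\C^2)$ we set
\begin{equation}
\J[u]:=\det\nabla u_1+\det\nabla u_2,\qquad h_u:=\big(\partial_ku\cdot\partial_lu\big)_{k,l=1,2},
\end{equation}
where $\C$ is identified with $\mathbb{R}^2$ and the dot is the real scalar product. The map $u$ is called \emph{Lagrangian} if $\J[u]=0$ almost everywhere. Its area and Dirichlet energy are
\begin{equation}
\A[u]:=\int_\ba\diff x\,\sqrt{\det h_u},\qquad \E[u]:=\frac12\int_\ba\diff x\,|\nabla u|^2 .
\end{equation}
One has $\A[u]\leq\E[u]$, with equality exactly when $u$ is weakly conformal, i.e., when $h_u$ is a multiple of the identity almost everywhere. The \emph{area measure} $\am_u$ is the push-forward of $\sqrt{\det h_u}\,\diff x$ under $u$.

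Up to a dilation and a unitary map, the part of the Schoen-Wolfson cone lying in a ball around the vertex is $\cone_{p,q}:=U_{p,q}(\overline\ba)$, where
\begin{equation}\label{cone}
U_{p,q}(re^{i\vartheta}):=r^{\sqrt{pq}}\,\gamma_{p,q}(e^{i\vartheta}),\qquad
\gamma_{p,q}(e^{i\vartheta}):=\big(\sqrt q\,e^{ip\vartheta},\sqrt p\,e^{-iq\vartheta}\big).
\end{equation}
This map is Lagrangian and weakly conformal, and
\begin{equation}\label{cone area}
\A[U_{p,q}]=\E[U_{p,q}]=\pi(p+q)\sqrt{pq}.
\end{equation}
We minimize over the domain $\dom_{p,q}$ of all Lagrangian maps $u\in H^1(\ba;\C^2)$ whose trace has the form
\begin{equation}\label{bc}
u|_{\partial\ba}=\gamma_{p,q}\circ f,\qquad f:\partial\ba\to\partial\ba\ \text{ continuous and of degree }1 .
\end{equation}
The boundary parametrization $f$ is free and need not be monotone. No interior continuity is assumed.

\medskip

Before stating the results we describe the method, which is taken from the Gross-Pitaevskii theory of rotating condensates. To exclude vortices from the bulk of a giant vortex state, Correggi, Pinsker, Rougerie and Yngvason \cite{CPRY} (see also \cite{CRY}) proceed in three steps. They factor out a radial profile, following \cite{LM}. They then introduce a potential function $F$ and integrate by parts, which turns the momentum term $\nabla^\perp F\cdot(iu,\nabla u)$ into the vorticity weighted by $F$. Finally they show that a cost function, comparing the kinetic energy of a vortex with its gain from $F$, is positive. The boundary term left by the integration by parts needs a separate argument.

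We use the same integration by parts in the opposite direction. The Lagrangian constraint says that the total vorticity of $(u_1,u_2)$ vanishes, so a momentum term can be \emph{added} to the energy without changing it. With $F=\log r$, the cost of a mode with winding number $j$ becomes
\begin{equation}\label{cost}
H(j):=j(j+1).
\end{equation}
This is negative for $-1<j<0$, but it is nonnegative on the integers. Factoring out the radial profiles then leaves only a boundary energy depending on $f$. The main step is to show that this energy is minimized by the cone once the pole of $F$ has been suitably placed.

\subsection{The Lagrangian Plateau Problem: Minimality of the $(1,2)$ Cone}

Our main result is the following.

\begin{teo}[\textbf{Area minimality of the $(1,2)$ cone}]\label{main}
\mbox{}\\
For every $u\in\dom_{1,2}$,
\begin{equation}\label{main ineq}
\A[u]\geq3\sqrt2\,\pi=\A[U_{1,2}].
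\end{equation}
If equality holds, then $\am_u$ is the two-dimensional Hausdorff measure restricted to $\cone_{1,2}$. If in addition $u$ is weakly conformal, then $u=U_{1,2}\circ M$ for a conformal automorphism $M$ of $\ba$.
\end{teo}

\begin{rem}{Role of the constraint}
The curve $\gamma_{1,2}$ bounds the smooth disc $x\mapsto(\sqrt2\,x,\bar x^2)$, which is not Lagrangian and has area $4\pi<3\sqrt2\,\pi$. A calibration of the unconstrained problem therefore cannot give \eqref{main ineq}.
\end{rem}

\begin{rem}{Class of competitors}
As in the mapping problem of \cite{SW}, the competitors are discs. We make no claim about surfaces of higher genus or non-orientable ones. On the other hand the proof applies unchanged to discs in $\C^n$, $n\geq2$, satisfying $\sum_k\det\nabla u_k=0$ and spanning $\gamma_{1,2}\subset\C^2\times\{0\}$.
\end{rem}

\subsection{Incompressible Elasticity: The Double-Covering Map}

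The double-covering map and the class of admissible deformations are
\begin{equation}
y_*(re^{i\vartheta}):=\frac r{\sqrt2}\,e^{2i\vartheta},\qquad
\dom^{\rm el}:=\big\{y\in H^1(\ba;\C):\ \det\nabla y=1\text{ a.e.},\ y=y_*\text{ on }\partial\ba\big\}.
\end{equation}
We denote by $\lambda_1,\lambda_2$ the singular values of $\nabla y$, i.e., the principal stretches. For $y_*$ they are $\sqrt2$ and $1/\sqrt2$ at every point other than the origin.

\begin{teo}[\textbf{Global minimality of the double-covering map}]\label{elastic}
\mbox{}\\
Let $W:[2,\infty)\to\mathbb{R}$ be convex and strictly increasing. For every $y\in\dom^{\rm el}$,
\begin{equation}\label{elastic ineq}
\int_\ba\diff x\,W(\lambda_1+\lambda_2)\geq\pi\,W\big(3/\sqrt2\big),
\end{equation}
with equality if and only if $y=y_*$. In particular $y_*$ is the unique minimizer of the Dirichlet energy in $\dom^{\rm el}$, and
\begin{equation}\label{dirichlet remainder}
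\int_\ba\diff x\,|\nabla y|^2\geq\frac{5\pi}2+\int_\ba\diff x\,\Big(\lambda_1+\lambda_2-\frac3{\sqrt2}\Big)^2 .
\end{equation}
\end{teo}

\begin{rem}{Admissible materials}
The theorem covers the Ogden energies $\lambda_1^\alpha+\lambda_2^\alpha$ for all $\alpha\geq1$. Indeed, if $\lambda_{1,2}=e^{\pm\tau}$, the derivative of this energy with respect to $\lambda_1+\lambda_2$ is $\alpha\sinh(\alpha\tau)/\sinh\tau$, which is positive and nondecreasing for $\tau>0$.
\end{rem}

\begin{rem}{Why one passes to the graph}
A logarithmic Lagrange multiplier and a Fourier decomposition were already used for this problem in \cite{Be}. In the coordinates of the reference disc they lead to the cost $j(j-\frac32)$, which is negative at $j=1$. We work instead in conformal coordinates on the graph of the competitor, where the cost is \eqref{cost}. The price is that the boundary parametrization is no longer known.
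\end{rem}

\subsection{The Other Stable Cones}

For general $p$ the method gives the following.

\begin{teo}[\textbf{Minimality properties of the $(p,p+1)$ cones}]\label{others}
\mbox{}\\
Let $p\geq1$, $q=p+1$ and $u\in\dom_{p,q}$.
\begin{enumerate}
\item If $u=\gamma_{p,q}$ on $\partial\ba$, then $\E[u]\geq\E[U_{p,q}]$, with equality only for $u=U_{p,q}$.
\item Let $m>p$ be an integer and $\zeta=e^{2\pi i/m}$. If
\begin{equation}\label{equivariance}
u_1(\zeta x)=\zeta^pu_1(x),\qquad u_2(\zeta x)=\zeta^{-q}u_2(x),
\end{equation}
then $\A[u]\geq\A[U_{p,q}]$.
\end{enumerate}
\end{teo}

\begin{rem}{What remains open}
For $p\geq2$ we do not decide whether $\cone_{p,p+1}$ minimizes area among all Lagrangian discs. Theorem \ref{main} thus proves that the cone singled out by Schoen and Wolfson is minimizing, but not that it is the only one. By Theorem \ref{others}, a competitor of smaller area would have to break all the symmetries \eqref{equivariance} with $m>p$.
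\end{rem}

\subsection{Organization of the Paper}

In Section \ref{sec prelim} we introduce the potential function, decouple the energy and prove the first part of Theorem \ref{others}. Section \ref{sec cone} contains the estimate of the boundary energy and the proof of Theorem \ref{main}. Theorem \ref{elastic} is derived in Section \ref{sec elastic}, and symmetric competitors are treated in Section \ref{sec symm}. The passage from the area to the Dirichlet energy is classical. The Appendix proves it in the form we need.

\section{Preliminary Estimates: Potential Function and Energy Decoupling}\label{sec prelim}

For $u\in H^1(\ba;\C^2)$ we write
\begin{equation}
u(re^{i\vartheta})=\sum_{j\in\Z}c_j(r)e^{ij\vartheta},\qquad c_j(r)\in\C^2 .
\end{equation}
The functions $c_j$ belong to $H^1(\delta,1)$ for every $\delta>0$, and the $c_j(1)$ are the Fourier coefficients of the trace. By Parseval's identity,
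\begin{equation}\label{parseval}
\E[u]=\pi\sum_{j\in\Z}\int_0^1\diff r\,\Big\{r|c_j'|^2+\frac{j^2}r|c_j|^2\Big\}.
\end{equation}
The current $(iu,\nabla u):=\sum_k\operatorname{Im}(\bar u_k\nabla u_k)$ has vorticity $2\J[u]$. For the potential function $F(r):=\log r$ we have $\nabla^\perp F=r^{-1}\vec e_\vartheta$, and the associated momentum term is
\begin{equation}\label{momentum}
\mathcal{M}[u]:=\frac12\int_0^1\diff r\,r\int_0^{2\pi}\diff\vartheta\;\nabla^\perp F\cdot(iu,\nabla u)=\pi\sum_{j\in\Z}\int_0^1\diff r\,\frac jr|c_j|^2 .
\end{equation}
The last expression converges absolutely, by \eqref{parseval} and $|j|\leq j^2$.

\begin{lem}[\textbf{Vanishing of the momentum term}]\label{lem momentum}
\mbox{}\\
If $u\in H^1(\ba;\C^2)$ is Lagrangian, then $\mathcal{M}[u]=0$.
\end{lem}

\begin{proof}
For smooth $u$ and $0<r\leq1$, Stokes' theorem gives
\begin{equation}\label{stokes}
\int_{|x|<r}\diff x\,\J[u]=\frac12\int_0^{2\pi}\diff\vartheta\,(iu,\partial_\vartheta u)(re^{i\vartheta})=\pi\sum_{j\in\Z}j|c_j(r)|^2 .
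\end{equation}
The first and last members are continuous on $H^1(\ba;\C^2)$, since the trace on $\{|x|=r\}$ is continuous into $H^{1/2}$. They are therefore equal for all $u\in H^1(\ba;\C^2)$. If $u$ is Lagrangian, the sum vanishes for every $r$, and we insert this in \eqref{momentum}.
\end{proof}

Since the cost function \eqref{cost} is nonnegative on $\Z$, we can define
\begin{equation}
\Lambda_j:=\sqrt{H(j)}=\sqrt{j(j+1)},\qquad j\in\Z .
\end{equation}
The radial profile associated with the winding number $j$ is $r^{\Lambda_j}$.

\begin{pro}[\textbf{Energy decoupling}]\label{decoupling}
\mbox{}\\
Let $u\in H^1(\ba;\C^2)$ be Lagrangian. Then
\begin{equation}\label{decoupled}
\E[u]=\pi\sum_{j\in\Z}\Lambda_j|c_j(1)|^2+\pi\sum_{j\in\Z}\int_0^1\diff r\,r^{1+2\Lambda_j}\Big|\big(r^{-\Lambda_j}c_j\big)'\Big|^2 .
\end{equation}
\end{pro}

\begin{proof}
Adding \eqref{momentum} to \eqref{parseval} and using Lemma \ref{lem momentum},
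\[
\E[u]=\pi\sum_{j\in\Z}\int_0^1\diff r\,\Big\{r|c_j'|^2+\frac{\Lambda_j^2}r|c_j|^2\Big\}.
\]
The integrand equals
\[
r^{1+2\Lambda_j}\Big|\big(r^{-\Lambda_j}c_j\big)'\Big|^2+\Lambda_j\big(|c_j|^2\big)' .
\]
If $\Lambda_j=0$ there is nothing more to do. Otherwise $\int_0^1\diff r\,r^{-1}|c_j|^2<\infty$, so $c_j(r_n)\to0$ along some sequence $r_n\to0$. We integrate over $(r_n,1)$ and let $n\to\infty$. All the terms in \eqref{decoupled} are nonnegative, so the resulting identities can be summed over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{others}, part 1]
The only nonzero coefficients of the trace are $c_p(1)=(\sqrt q,0)$ and $c_{-q}(1)=(0,\sqrt p)$. Since $q=p+1$, we have $\Lambda_p=\Lambda_{-q}=\sqrt{pq}$. The first sum in \eqref{decoupled} is thus equal to \eqref{cone area}. The second vanishes only if $c_j(r)=r^{\Lambda_j}c_j(1)$ for all $j$, which means $u=U_{p,q}$.
\end{proof}

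To deal with other boundary parametrizations we need two more facts.

\begin{lem}[\textbf{Useful properties of $\Lambda_j$}]\label{lem lambda}
\mbox{}\\
One has $\Lambda_{-1-j}=\Lambda_j$ for all $j\in\Z$. Moreover, for every integer $p\geq1$,
\begin{equation}\label{line}
\Lambda_j\geq j+\Lambda_p-p\qquad\text{if }j\geq p\text{ or }j\leq-1 .
\end{equation}
\end{lem}

\begin{proof}
The symmetry is that of $H$. For $j\geq1$ the quantity $\Lambda_j-j=\big(1+\sqrt{1+1/j}\big)^{-1}$ is increasing and smaller than $\frac12$. This gives \eqref{line} for $j\geq p$, and shows that its right-hand side is negative for $j\leq-1$.
\end{proof}

The second fact is the Fourier formula for the degree (see \cite{Br}). If $g:\partial\ba\to\partial\ba$ is continuous and belongs to $H^{1/2}$, its Fourier coefficients $\hat g_j$ satisfy
\begin{equation}\label{degree}
\sum_{j\in\Z}|\hat g_j|^2=1,\qquad\sum_{j\in\Z}j|\hat g_j|^2=\deg g ,
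\end{equation}
and both series converge absolutely.

\section{The $(1,2)$ Cone}\label{sec cone}

In this section we write $U:=U_{1,2}$ and $\dom:=\dom_{1,2}$. If $u\in\dom$, its trace is $(\sqrt2f,\bar f^2)$, so both $f$ and $g:=f^2$ are continuous and belong to $H^{1/2}$. The $j$-th Fourier coefficient of $\bar g$ is the conjugate of $\hat g_{-j}$, and $\Lambda_{-j}=\Lambda_{j-1}$. Proposition \ref{decoupling} therefore gives
\begin{equation}\label{reduction}
\E[u]\geq\pi\K[f],\qquad\K[f]:=2\sum_{j\in\Z}\Lambda_j|\hat f_j|^2+\sum_{j\in\Z}\Lambda_{j-1}|\hat g_j|^2 .
\end{equation}
For the identity map, $\K=3\sqrt2$.

\subsection{Choice of the Pole}

The Dirichlet energy is conformally invariant but the boundary energy $\K$ is not, because $F$ has its pole at the origin. It is not true that $\K\geq3\sqrt2$ in general. For the automorphisms
\[
M_a(x):=\frac{x+a}{1+\bar ax},\qquad a\in\ba,
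\]
one finds $\K[M_a]=3\sqrt2-6(2\sqrt2-\sqrt6)|a|^2+o(|a|^2)$. We thus have to place the pole according to the competitor. We do so by the conformal centering used by Szeg\H{o} \cite{Sz} and Hersch \cite{He} for eigenvalue bounds.

\begin{lem}[\textbf{Centering}]\label{centering}
\mbox{}\\
Let $f:\partial\ba\to\partial\ba$ be continuous and of degree $1$. There is a conformal automorphism $M$ of $\ba$ such that the Fourier coefficients of $f\circ M$ satisfy
\begin{equation}\label{centered}
(\widehat{f\circ M})_0=0,\qquad(\widehat{f\circ M})_1\geq0 .
\end{equation}
\end{lem}

\begin{proof}
The harmonic extension $\tilde f$ of $f$ is continuous on $\overline\ba$ and has nonzero degree on the boundary. It therefore vanishes at some $a\in\ba$. The function $\tilde f\circ M_a$ is harmonic, so the mean of $f\circ M_a$ is $\tilde f(a)=0$. A further rotation of the variable gives the second condition.
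\end{proof}

\subsection{Estimate of the Boundary Energy}

After centering, the first sum in $\K$ is at least its value for the cone. The second sum can still fall below its value for the cone, through the single coefficient $\hat g_1$. The point of the next proof is that $\hat g_1$ is then quadratic in the unwanted modes of $f$, and the first sum pays for those.

\begin{pro}[\textbf{Lower bound on the boundary energy}]\label{boundary}
\mbox{}\\
Let $f:\partial\ba\to\partial\ba$ be continuous, of degree $1$ and in $H^{1/2}$. If $\hat f_0=0$, then
\begin{equation}\label{boundary ineq}
\K[f]\geq3\sqrt2+\frac1{20}\big(1-|\hat f_1|^2\big).
\end{equation}
\end{pro}

\begin{proof}
Set
\[
P:=\sum_{j\geq2}|\hat f_j|^2,\qquad N:=\sum_{j\leq-1}|\hat f_j|^2,
\]
so that $P+N=1-|\hat f_1|^2\leq1$.

\emph{Step 1.} We estimate the first sum in $\K$. Let $\delta_j:=\Lambda_j-\sqrt2-\frac78(j-1)$. By \eqref{degree},
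\[
\sum_{j\in\Z}\Lambda_j|\hat f_j|^2=\sqrt2+\sum_{j\in\Z}\delta_j|\hat f_j|^2 .
\]
We have $\delta_1=0$, and the term $j=0$ is absent. For $j\geq2$, inequality \eqref{line} with $p=2$ gives
\[
\delta_j\geq\sqrt6-\sqrt2-1+\tfrac18(j-1)\geq\sqrt6-\sqrt2-\tfrac78>\tfrac4{25},
\]
because $\sqrt6-\sqrt2=1.0352\ldots>1.035$. For $j\leq-1$ we have $\delta_j\geq\frac74-\sqrt2>\frac13$. Hence
\begin{equation}\label{first sum}
2\sum_{j\in\Z}\Lambda_j|\hat f_j|^2\geq2\sqrt2+\frac8{25}P+\frac23N .
\end{equation}

\emph{Step 2.} For the second sum we use \eqref{line} with $p=1$. It gives $\Lambda_{j-1}\geq\sqrt2+(j-2)$ for all $j\neq1$, while for $j=1$ the right-hand side exceeds the left by $\sqrt2-1$. Since $\deg g=2$, formula \eqref{degree} yields
\begin{equation}\label{second sum}
\sum_{j\in\Z}\Lambda_{j-1}|\hat g_j|^2\geq\sqrt2-(\sqrt2-1)|\hat g_1|^2 .
\end{equation}

\emph{Step 3.} Since $g=f^2$ and $\hat f_0=0$,
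\[
\hat g_1=\sum_{j\in\Z}\hat f_j\hat f_{1-j}=2\sum_{j\geq2}\hat f_j\hat f_{1-j},
\]
and the Cauchy-Schwarz inequality gives $|\hat g_1|^2\leq4PN$. Moreover
\[
25PN=(P+N)(4P+9N)-(2P-3N)^2\leq4P+9N .
\]
As $4(\sqrt2-1)<\frac53$, we obtain
\begin{equation}\label{loss}
(\sqrt2-1)|\hat g_1|^2\leq\frac4{15}P+\frac35N .
\end{equation}
Combining \eqref{first sum}, \eqref{second sum} and \eqref{loss},
\[
\K[f]\geq3\sqrt2+\frac4{75}P+\frac1{15}N,
\]
which implies \eqref{boundary ineq}.
\end{proof}

\begin{rem}{The restriction to $p=1$}
For general $p$, a perturbation of the boundary parametrization with frequency $k$ changes the analogue of $\K$, to second order, by a positive multiple of $\Lambda_{p+k}+\Lambda_{p-k}-2\Lambda_p$. This is negative for $1\leq k\leq p$, by concavity. Moving the pole removes only the frequency $k=1$.
\end{rem}

\subsection{Completion of the Proof}

\begin{proof}[Proof of Theorem \ref{main}]
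\mbox{}

\emph{Step 1.} Let $u\in\dom$. For $\eps\in(0,1)$, Proposition \ref{reparam} in the Appendix provides $v_\eps\in\dom$ with
\begin{equation}\label{almost conformal}
\am_{v_\eps}=\am_u,\qquad\E[v_\eps]\leq\A[u]+3\sqrt\eps\,\E[u].
\end{equation}
Composition with a conformal automorphism preserves $\dom$, the energy and the area measure. By Lemma \ref{centering} we may therefore assume that the boundary parametrization $f_\eps$ of $v_\eps$ has mean zero and that its first Fourier coefficient $b_\eps$ is nonnegative. Then \eqref{reduction} and Proposition \ref{boundary} give
\begin{equation}\label{chain}
3\sqrt2\,\pi+\frac\pi{20}\big(1-b_\eps^2\big)\leq\E[v_\eps]\leq\A[u]+3\sqrt\eps\,\E[u].
\end{equation}
Since $b_\eps\leq1$, letting $\eps\to0$ proves \eqref{main ineq}.

\emph{Step 2.} Assume that $\A[u]=3\sqrt2\,\pi$. By \eqref{chain}, $\E[v_\eps]\to\E[U]$ and $b_\eps\to1$. Thus $f_\eps$ tends to the identity in $L^2(\partial\ba)$, and the traces of $v_\eps$ tend to $\gamma_{1,2}$ in $L^2(\partial\ba)$. The maps $v_\eps$ have bounded energies and bounded traces, so they are bounded in $H^1$. Along a subsequence they converge, weakly in $H^1$ and almost everywhere, to a map $v$ with trace $\gamma_{1,2}$ and $\E[v]\leq\E[U]$.

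The limit is Lagrangian. Indeed $2\J[v_\eps]$ is the curl of $(iv_\eps,\nabla v_\eps)$, and this current converges in the sense of distributions, since $v_\eps\to v$ strongly in $L^2$. Part 1 of Theorem \ref{others} now gives $v=U$. As the energies converge, the convergence is strong in $H^1$. Hence $\sqrt{\det h_{v_\eps}}\to\sqrt{\det h_U}$ in $L^1(\ba)$, and for every bounded continuous function $\chi$ on $\C^2$,
\[
\int\chi\,\diff\am_u=\int_\ba\diff x\,\chi(v_\eps)\sqrt{\det h_{v_\eps}}\;\longrightarrow\;\int_\ba\diff x\,\chi(U)\sqrt{\det h_U}.
\]
So $\am_u=\am_U$. The map $U$ is injective and is a smooth immersion away from the origin, so $\am_U$ is the Hausdorff measure on $\cone_{1,2}$.

\emph{Step 3.} If $u$ is also weakly conformal, then $\E[u]=3\sqrt2\,\pi$. Let $M$ be given by Lemma \ref{centering}. Applying \eqref{reduction} and \eqref{boundary ineq} to $u\circ M$, we find $(\widehat{f\circ M})_1=1$, so that $f\circ M$ is the identity. Part 1 of Theorem \ref{others} gives $u\circ M=U$.
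\end{proof}

\section{The Double-Covering Map}\label{sec elastic}

\begin{proof}[Proof of Theorem \ref{elastic}]
Given $y\in\dom^{\rm el}$, set
\begin{equation}
u(x):=\sqrt2\,\big(x,\overline{y(x)}\big).
\end{equation}
Then $\J[u]=2-2\det\nabla y=0$ and the trace of $u$ is $\gamma_{1,2}$, so $u\in\dom_{1,2}$. We have $h_u=2\big(\mathrm{Id}+(\nabla y)^T\nabla y\big)$. Since $\lambda_1\lambda_2=1$,
\begin{equation}\label{area element}
\sqrt{\det h_u}=2\sqrt{(1+\lambda_1^2)(1+\lambda_2^2)}=2(\lambda_1+\lambda_2).
\end{equation}
Theorem \ref{main} therefore states that the mean value $\sigma$ of $\lambda_1+\lambda_2$ over $\ba$ satisfies
\begin{equation}\label{mean stretch}
\sigma=\frac{\A[u]}{2\pi}\geq\frac3{\sqrt2}.
\end{equation}
By Jensen's inequality and the monotonicity of $W$,
\[
\int_\ba\diff x\,W(\lambda_1+\lambda_2)\geq\pi W(\sigma)\geq\pi W\big(3/\sqrt2\big),
\]
which is \eqref{elastic ineq}. The map $y_*$ gives equality.

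Conversely, equality forces $\sigma=3/\sqrt2$, because $W$ is strictly increasing. By Theorem \ref{main}, the measure $\am_u$ is then carried by $\cone_{1,2}$. The density \eqref{area element} is at least $4$, so $u(x)\in\cone_{1,2}$ for almost every $x$. But
\[
\cone_{1,2}=\Big\{\sqrt2\,\big(x,\overline{y_*(x)}\big):\ x\in\overline\ba\Big\},
\]
and hence $y=y_*$ almost everywhere.

The Dirichlet energy corresponds to $W(s)=s^2-2$. With $s=\lambda_1+\lambda_2$ and $s_*=3/\sqrt2$,
\[
|\nabla y|^2=\tfrac52+2s_*(s-s_*)+(s-s_*)^2 .
\]
Integrating and using \eqref{mean stretch}, we obtain \eqref{dirichlet remainder}.
\end{proof}

\section{Competitors with a Discrete Symmetry}\label{sec symm}

The symmetry \eqref{equivariance} removes all the modes for which \eqref{line} fails, and no centering is needed.

\begin{proof}[Proof of Theorem \ref{others}, part 2]
By Proposition \ref{reparam}, it suffices to prove that $\E[v]\geq\pi(p+q)\Lambda_p$ for every $v\in\dom_{p,q}$ satisfying \eqref{equivariance}. Write the trace of $v$ as $(\sqrt q\,\varphi,\sqrt p\,\psi)$. The functions $\varphi$ and $\psi$ are continuous, unimodular and in $H^{1/2}$, with degrees $p$ and $-q$.

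By \eqref{equivariance}, $\hat\varphi_j=0$ unless $j\equiv p\pmod m$. Since $m>p$, every such $j$ satisfies $j\geq p$ or $j\leq-1$. Hence \eqref{line} and \eqref{degree} give
\[
\sum_{j\in\Z}\Lambda_j|\hat\varphi_j|^2\geq\sum_{j\in\Z}(j+\Lambda_p-p)|\hat\varphi_j|^2=\Lambda_p .
\]
Likewise $\hat\psi_j=0$ unless $-1-j\equiv q-1=p\pmod m$. Using $\Lambda_j=\Lambda_{-1-j}$,
\[
\sum_{j\in\Z}\Lambda_j|\hat\psi_j|^2\geq\sum_{j\in\Z}(-1-j+\Lambda_p-p)|\hat\psi_j|^2=-1+q+\Lambda_p-p=\Lambda_p .
\]
The result follows from Proposition \ref{decoupling}.
\end{proof}

\section*{Appendix A}
\addcontentsline{toc}{section}{Appendix A}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{pro}{0}

We prove a version of Morrey's lemma on almost conformal parametrizations \cite{Mo}. It is important here that the map is only reparametrized and never smoothed, so that the Lagrangian constraint is preserved. We use two standard facts about quasiconformal maps (see \cite{Ah,AIM}).
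\begin{itemize}
\item[(Q1)] Let $G$ be a measurable field of symmetric positive definite $2\times2$ matrices on $\ba$, the ratio of whose eigenvalues is essentially bounded. There is an orientation-preserving quasiconformal homeomorphism $\Phi$ of $\ba$ onto itself with $\Phi(0)=0$ and
\begin{equation}\label{beltrami}
(\nabla\Phi)^T\nabla\Phi=\frac{\det\nabla\Phi}{\sqrt{\det G}}\,G\qquad\text{a.e.}
\end{equation}
It is unique up to composition on the left with a rotation, and it extends to a homeomorphism of $\overline\ba$.
\item[(Q2)] For such a map, $\Phi$ and $\Phi^{-1}$ preserve null sets, $\det\nabla\Phi>0$ almost everywhere, and the change of variables formula holds. Composition with $\Phi^{-1}$ preserves $H^1_{\rm loc}(\ba)$, obeys the chain rule, and increases the Dirichlet integral at most by a constant factor.
\end{itemize}

\begin{pro}[\textbf{Almost conformal reparametrization}]\label{reparam}
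\mbox{}\\
For every $u\in\dom_{p,q}$ and $\eps\in(0,1)$ there is $v\in\dom_{p,q}$ such that
\begin{equation}
\am_v=\am_u,\qquad\E[v]\leq\A[u]+3\sqrt\eps\,\E[u].
\end{equation}
If $u$ satisfies \eqref{equivariance}, then $v$ can be chosen to satisfy it too.
\end{pro}

\begin{proof}
Write $h:=h_u$. Set $G:=h+\eps(\tr h)\,\mathrm{Id}$ where $h\neq0$, and $G:=\mathrm{Id}$ elsewhere. The ratio of the eigenvalues of $G$ is at most $1+\eps^{-1}$. Let $\Phi$ be given by (Q1) and put $v:=u\circ\Phi^{-1}$.

To identify the trace, write $u=\tilde u+u^0$, where $\tilde u$ is harmonic and $u^0\in H^1_0$. The trace of $u$ is continuous, so $\tilde u$ is continuous on $\overline\ba$. By (Q2), $\tilde u\circ\Phi^{-1}$ belongs to $H^1(\ba)\cap C(\overline\ba)$. Approximating $u^0$ by smooth compactly supported maps and using (Q2) again, we see that $u^0\circ\Phi^{-1}\in H^1_0$. Thus $v\in H^1$, and its trace is $\gamma_{p,q}\circ f\circ\Phi^{-1}$. The map $f\circ\Phi^{-1}$ is continuous and has degree $1$.

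By the chain rule,
\[
\J[u]=(\J[v]\circ\Phi)\det\nabla\Phi,\qquad\sqrt{\det h}=\big(\sqrt{\det h_v}\circ\Phi\big)\det\nabla\Phi .
\]
Hence $v\in\dom_{p,q}$ and $\am_v=\am_u$. From \eqref{beltrami} and the matrix inequality $h\leq G$ we get
\[
\E[v]=\frac12\int_\ba\diff x\,\tr\big(hG^{-1}\big)\sqrt{\det G}\leq\int_{\{h\neq0\}}\diff x\,\sqrt{\det G}.
\]
On the last set $\det G=\det h+(\eps+\eps^2)(\tr h)^2$. Therefore
\[
\E[v]\leq\A[u]+2\sqrt{\eps+\eps^2}\,\E[u]\leq\A[u]+3\sqrt\eps\,\E[u].
\]

Finally, if \eqref{equivariance} holds, the metric $G$ is invariant under $x\mapsto\zeta x$, so $x\mapsto\Phi(\zeta x)$ also solves \eqref{beltrami}. By uniqueness, $\Phi(\zeta x)=\zeta'\Phi(x)$ for some $\zeta'$ of modulus $1$. The rotations of $\partial\ba$ by $\zeta$ and $\zeta'$ are then conjugate under an orientation-preserving homeomorphism. They have the same rotation number, so $\zeta'=\zeta$ and $v$ satisfies \eqref{equivariance}.
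\end{proof}

\end{document}
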